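\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\def\AA{\mathbb A}
\def\PP{\mathbb P}
\def\LLL{\mathbb L}
\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\C{\mathbb C}
\def\FF{\mathbb F}
\def\HH{\mathbb H}
\def\KK{\mathcal K}
\def\MM{\mathcal M}
\def\VV{\mathcal V}
\def\mm{\mathfrak m}
\def\cc{{\underline c}}
\def\one{\underline 1}
\DeclareMathOperator{\soc}{soc}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\rk}{rk}
\newcommand{\gb}[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}

\newenvironment{definition}
{\smallskip\noindent{\bf Definition\/}:}{\smallskip\par}
\newenvironment{corollary}
{\smallskip\noindent{\bf Corollary\/}.}{\smallskip\par}
\newenvironment{remark}
{\smallskip\noindent{\bf Remark\/}.}{\smallskip\par}
\newenvironment{proof}[1][Proof]
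{\noindent{\bf #1\/}.}{{ $\square$}\smallskip\par}

\title{Classes of punctual Hilbert schemes span the localized Grothendieck ring of varieties over $\Z$
\footnote{Math. Subject Class.: 14C05, 14G10, 05B35}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
The generating series of classes of Hilbert schemes of points on a smooth variety of dimension $d$ is known to be a power of a local series, formed by the punctual Hilbert schemes of $\AA^d$. We show that the coefficients of these local series are as general as possible. After inverting $\LLL$ and the elements $\LLL^i-1$, the class of every scheme of finite type over $\Z$ is a linear combination of them, with rational functions in $\LLL$ as coefficients. Consequently the number of points of any such scheme over $\FF_q$ is a linear combination of numbers of ideals in the rings $\FF_q[[x_1,\ldots,x_d]]$, and every irreducible Galois representation in the cohomology of a smooth projective variety over $\Q$ occurs, up to a Tate twist, in the class of a punctual Hilbert scheme.
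\end{abstract}

\section*{Introduction.}

Let $K_0(\VV_\Z)$ be the Grothendieck ring of schemes of finite type over $\Z$, and let $\LLL$ be the class of the affine line. Put
$$
R=\Z\left[\LLL,\ \LLL^{-1},\ (\LLL^i-1)^{-1}\ (i\ge1)\right],\qquad
\KK=K_0(\VV_\Z)\otimes_{\Z[\LLL]}R.
$$
Varieties over a field $F$ define in the same way a ring $\KK_F$, which is the Grothendieck ring of algebraic stacks over $F$ (\cite{Ek}). Base change gives a homomorphism $\KK\to\KK_F$, surjective if $F$ is a prime field. Let $H^n_X$ be the Hilbert scheme of $n$ points on $X$. The punctual Hilbert scheme $H^n_{\AA^d,0}$ parametrizes ideals of colength $n$ in the ring of power series in $d$ variables. It is defined over $\Z$. Write $\HH_X(t)$ and $\HH_{\AA^d,0}(t)$ for the generating series of the classes of these schemes. S.M.~Gusein-Zade, I.~Luengo and A.~Melle--Hern\'andez proved in \cite{GLM} that, in terms of their power structure,
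\begin{equation}\label{eq1}
\HH_X(t)=\left(\HH_{\AA^d,0}(t)\right)^{[X]}
\end{equation}
for a smooth complex quasi-projective variety $X$ of dimension $d$. This leaves the problem of understanding the local series. For $d=2$ it equals $\prod_{k\ge1}(1-\LLL^{k-1}t^k)^{-1}$ (\cite{ES}, \cite{Got}). M.~Graffeo, S.~Monavari, R.~Moschetti and A.T.~Ricolfi \cite{GMMR} computed $[H^n_{\AA^d,0}]$ for $n\le8$ and all $d$. They obtained polynomials in $\LLL$ and asked for which $n$ and $d$ the class is such a polynomial.

Here we prove that {\em the classes $[H^n_{\AA^d,0}]$ span the whole ring $\KK$ as an $R$-module} (Theorem~\ref{theo1}). This remains true if $n$ is restricted to any infinite set. Thus a general formula for the local series in (\ref{eq1}) has to involve the classes of all varieties over $\Q$. In particular, for each sufficiently large $n$, the class $[H^n_{\AA^d,0}]$ is a polynomial in $\LLL$ for at most $n-1$ values of $d$. The proof uses arbitrarily large $d$, and it does not decide what happens in a given dimension such as $d=3$.

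Several forms of Murphy's law in the sense of \cite{Vak} are known for Hilbert schemes of points. Their Hilbert function strata have arbitrary singularities (\cite{Erm}), so do the schemes themselves up to retraction (\cite{Jel}), and they have irrational components (\cite{FPS}). These results exhibit a complicated part of the Hilbert scheme. They do not control its class, in which that part may cancel against the others. For a recent example where such a cancellation is excluded, in the count of ideals of a nilpotent Lie ring, see \cite{dSL}. The model for Theorem~\ref{theo1} is the theorem of P.~Belkale and P.~Brosnan \cite{BB} on graph hypersurfaces. From it we take the ring $R$ and the plan of reaching the realization spaces of matroids, which are universal by the theorem of N.E.~Mn\"ev \cite{Mn}.

The difficulty is that only two parameters, $n$ and $d$, are available, and they do not single out any stratum. We separate strata by the way their classes grow when variables are added. This gives successively the classes of the sets of ideals with a given number of generators, of matrices of linear forms with a given Hilbert series, and of configurations of points in the plane with given collinear triples.

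\section{Counting in the Grothendieck ring.}

We describe constructible sets over $\Z$ by their points over an arbitrary field $F$. All maps between them are given by linear algebra (kernels, images, spans), and so are morphisms on the strata of a suitable stratification. The following standard fact will be used without further reference.

\begin{proposition}\label{prop1}
Let $Y\to Z$ be such a map and let $c\in\KK$. Suppose that, for every point of $Z$ with residue field $F$, the class of the fibre in $\KK_F$ is the image of $c$. Then $[Y]=c\,[Z]$. In particular $[Y]=[Z]$ if the map is bijective on points over every field.
\end{proposition}

\begin{proof}
The identity at a generic point of $Z$ involves finitely many varieties, isomorphisms and closed embeddings. It therefore extends over a non-empty open subset, and one concludes by noetherian induction.
\end{proof}

The classes $[\GL_r]$ and $[\PGL_r]$ are units of $R$. For all $e\ge0$ the class of the Grassmannian of $j$-dimensional subspaces of $F^e$ is
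$$
\gb{e}{j}=\prod_{i=0}^{j-1}\frac{\LLL^{e-i}-1}{\LLL^{i+1}-1}
$$
(it vanishes for $e<j$).

\begin{definition}
A sequence $a(e)\in\KK$ is {\em polynomial in $\LLL^e$} if there is $f\in\KK[y]$ such that $a(e)=f(\LLL^e)$ for all $e\ge0$.
\end{definition}

For example, $\gb{e}{j}$ is polynomial in $\LLL^e$ for fixed $j$.

\begin{proposition}\label{prop2}
Let $\MM\subset\KK$ be an $R$-submodule. Let $a_1(e),\ldots,a_k(e)$ be polynomial in $\LLL^e$, and let $p_1,\ldots,p_k$ be integer-valued polynomials with $\deg(p_i-p_j)\ge2$ for $i\ne j$. If $\sum_i\LLL^{p_i(e)}a_i(e)\in\MM$ for infinitely many $e\ge0$, then $a_i(e)\in\MM$ for all $i$ and all $e\ge0$.
\end{proposition}

\begin{proof}
The sum has the form $\sum_{l=1}^m b_l\LLL^{f_l(e)}$, where the $b_l$ are the coefficients of the $a_i$ and the $f_l$ are the polynomials $p_i(e)+je$. No two of the $f_l$ differ by a constant. To get $b_l\in\MM$, it is enough to show that the vectors $(\LLL^{f_1(e)},\ldots,\LLL^{f_m(e)})$, for the given values of $e$, generate $R^m$. By Nakayama's lemma this can be checked over the residue field of each maximal ideal of $R$.

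Such a field is generated by the image $q$ of $\LLL$, which is neither zero nor a root of unity. Hence it has an absolute value with $|q|\ne1$. (This is clear if $q$ is transcendental over the prime field. Otherwise the field is a number field and this is Kronecker's theorem.) In a non-trivial linear combination of the sequences $q^{f_l(e)}$, one term dominates the others as $e\to\infty$. So the combination cannot vanish for infinitely many $e$.
\end{proof}

\section{Classes of punctual Hilbert schemes.}

\begin{theorem}\label{theo1}
The classes $[H^n_{\AA^d,0}]$ span $\KK$ as an $R$-module. More precisely, let $\Sigma$ be a set of pairs of positive integers such that, for infinitely many $n$, there are at least $n$ values of $d$ with $(n,d)\in\Sigma$. Then the classes $[H^n_{\AA^d,0}]$ with $(n,d)\in\Sigma$ span $\KK$.
\end{theorem}

The proof takes this section and the next two. From now on $\MM$ is the $R$-span of the classes $[H^n_{\AA^d,0}]$, $(n,d)\in\Sigma$.

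Let $S_e=F[[x_1,\ldots,x_e]]$, let $\mm=\mm_e$ be its maximal ideal, and let $\nu_j(e)=\binom{e+j-1}{j}$ be the number of monomials of degree $j$. Let $Q_e(r)$ be the set of ideals $I\subset\mm^2$ with $\dim\mm^2/I=r$.

\begin{proposition}\label{prop3}
For each $r\ge0$ one has $[Q_e(r)]\in\MM$ for infinitely many~$e$.
\end{proposition}

\begin{proof}
We use the stratification by embedding dimension from \cite{GMMR}:
\begin{equation}\label{eq2}
[H^n_{\AA^d,0}]=\sum_{e=0}^{n-1}\gb{d}{e}\,\LLL^{(d-e)(n-1-e)}\,[Q_e(n-1-e)].
\end{equation}
It is valid over $\Z$. Indeed, let the image in $\mm/\mm^2$ of an ideal $I\subset S_d$ of colength $n$ be spanned by $x_{e+1},\ldots,x_d$. Then $S_e\to S_d/I$ is surjective with kernel $I'\in Q_e(n-1-e)$. The ideal $I$ is determined by $I'$ and by the images of $x_{e+1},\ldots,x_d$, which are arbitrary elements of $\mm_e^2/I'$.

The coefficient of $[Q_e(n-1-e)]$ in (\ref{eq2}) is a polynomial of degree $n-1$ in $y=\LLL^d$, whose lowest term is a unit times $y^{n-1-e}$. These $n$ polynomials form an $R$-basis of the polynomials of degree less than $n$. The Vandermonde determinant of $n$ distinct powers of $\LLL$ is a unit of $R$. Therefore, if $(n,d)\in\Sigma$ for $n$ values of $d$, all the classes $[Q_e(n-1-e)]$ lie in $\MM$.
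\end{proof}

Let $\mu(I)=\dim I/\mm I$ be the minimal number of generators of an ideal $I$.

\begin{proposition}\label{prop4}
For all $e$, $r$ and $\mu$, the class of $\{I\in Q_e(r):\mu(I)=\mu\}$ lies in $\MM$.
\end{proposition}

\begin{proof}
The socle $\soc M$ of a module $M$ is the submodule annihilated by $\mm$. Let $Q_e(\kappa,\sigma)$ be the set of $I\in Q_e(\kappa+\sigma)$ with $\dim\soc(\mm^2/I)=\sigma$. We first show that its class lies in $\MM$.

Let $G_e(\kappa,\sigma)$ be the set of the following data: commuting nilpotent operators $X_1,\ldots,X_e$ on $M=F^{\kappa+\sigma}$ which make it an $S_e$-module with $\dim\soc M=\sigma$, and a homomorphism $\psi:\mm^2\to M$ such that $\psi(\mm^2)+\soc M=M$. Put $g_e(\kappa,\sigma)=[G_e(\kappa,\sigma)]/[\GL_{\kappa+\sigma}]$.

For such data, $M$ is the direct sum of $M'=\psi(\mm^2)$ and a subspace of the socle. Hence $\ker\psi\in Q_e(\kappa,\tau)$ for some $\tau\le\sigma$. The data with a given kernel form, over every field, one orbit of $\GL_{\kappa+\sigma}$. The stabilizer consists of the automorphisms of $M'\oplus F^{\sigma-\tau}$ identical on $M'$, so it is $\GL_{\sigma-\tau}\ltimes\Hom(F^{\sigma-\tau},\soc M')$. Thus
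\begin{equation}\label{eq3}
g_e(\kappa,\sigma)=\sum_{\tau\le\sigma}\frac{\LLL^{-\tau(\sigma-\tau)}}{[\GL_{\sigma-\tau}]}\,[Q_e(\kappa,\tau)],
\qquad
[Q_e(\kappa,\tau)]=\sum_{\sigma\le\tau}c_{\tau,\sigma}\,g_e(\kappa,\sigma).
\end{equation}
The second system is the inverse of the first. Its coefficients $c_{\tau,\sigma}\in R$ do not depend on $e$ or $\kappa$, and $c_{\sigma,\sigma}=1$.

Now we find the dependence of $g_e(\kappa,\sigma)$ on $e$. The linear forms which act on $M$ as zero form a subspace of some codimension $j\le(\kappa+\sigma)^2$. Suppose it is spanned by $x_{j+1},\ldots,x_e$. Looking at monomials, one sees that
$$
\mm_e^2/(x_{j+1},\ldots,x_e)\mm_e^2\;\cong\;\mm_j^2\oplus F^{\,\nu_2(e)-\nu_2(j)}
$$
as $S_j$-modules. The restriction of $\psi$ to the second summand is an arbitrary linear map to $\soc M$, and it does not affect the condition on $\psi$. Therefore
$$
[G_e(\kappa,\sigma)]=\LLL^{\sigma\nu_2(e)}\sum_{j\le(\kappa+\sigma)^2}\gb{e}{j}\,\LLL^{-\sigma\nu_2(j)}\,[G^\circ_j(\kappa,\sigma)],
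$$
where $G_j^\circ\subset G_j$ is the subset on which $X_1,\ldots,X_j$ are linearly independent. So $\LLL^{-\sigma\nu_2(e)}g_e(\kappa,\sigma)$ is polynomial in $\LLL^e$.

By (\ref{eq3}),
$$
[Q_e(r)]=\sum_{\sigma=0}^r\ \sum_{\kappa=0}^{r-\sigma}c_{r-\kappa,\sigma}\,g_e(\kappa,\sigma).
$$
We apply Propositions~\ref{prop3} and \ref{prop2}, with the polynomials $\sigma\nu_2(e)$. It follows that the inner sum lies in $\MM$ for all $r$, $\sigma$ and $e$. Its last term is $g_e(r-\sigma,\sigma)$. By induction on $\kappa$, all the $g_e(\kappa,\sigma)$ lie in $\MM$, and by (\ref{eq3}) so do all the $[Q_e(\kappa,\sigma)]$.

Finally, let $q_\mu$ be the class in the statement. Count in two ways the pairs of ideals $I'\subset I$ with $I\in Q_e(r)$, $\mm I\subset I'$ and $\dim I/I'=j$:
$$
\sum_{\mu\ge j}\gb{\mu}{j}\,q_\mu=\sum_{\sigma}\gb{\sigma}{j}\,[Q_e(r+j-\sigma,\sigma)]\in\MM.
$$
Only finitely many $q_\mu$ are non-zero. Descending induction on $j$ gives $q_j\in\MM$.
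\end{proof}

\section{Matrices of linear forms.}

An ideal with almost as many generators as a power of $\mm$ of almost the same colength is close to that power.

\begin{proposition}\label{prop5}
Fix $s\ge2$ and $m\ge0$. For all sufficiently large $e$ and over every field, an ideal $I\subset S_e$ with
$$
\dim S_e/I=\dim S_e/\mm^{s+1}-m,\qquad \mu(I)\ge\nu_{s+1}(e)-me
$$
satisfies $\mm^{s+1}\subset I\subset\mm^s$.
\end{proposition}

\begin{proof}
The conclusion depends only on the Hilbert function of $S_e/I$. Pass to the initial ideal for a monomial order which selects the leading monomial among those of lowest degree. This preserves the Hilbert function and does not decrease $\mu$. So we may assume that $I$ is monomial. All bounds below depend only on $s$ and $m$.

Let $a_j$ be the number of monomials of degree $j$ in $I$, let $a=a_s$, and let $r$ be the number of monomials of degree greater than $s$ outside $I$. Then $a_0+\ldots+a_s=m+r$. Since $a_j\le a_{j+1}$, we have $r\le(s+1)a=O(e^s)$. Let $l$ be the least positive integer with $\nu_{s+1}(l)\ge r$. Then $l=O(e^{s/(s+1)})=o(e)$. Let $a^+$ be the number of monomials of degree $s+1$ divisible by a monomial of degree $s$ in $I$.

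The ideal $I$ has at most $m+r$ minimal generators of degree at most $s$, and at most $\nu_{s+1}(e)-a^+$ of degree $s+1$. For the higher degrees we use Macaulay's theorem (\cite[\S4.2]{BH}): given $h$ monomials of degree $j$, the number of monomials of degree $j+1$ all of whose divisors of degree $j$ are among them is largest for the $h$ lexicographically last monomials. If $j\ge s+1$ and $h\le r$, these last monomials involve at most $l$ variables, and the number in question is at most $lh$. Apply this to the monomials of degree $j$ outside $I$ and sum over $j\ge s+1$. We see that $I$ has at most $lr$ minimal generators of degree greater than $s+1$. The assumption on $\mu(I)$ now gives
\begin{equation}\label{eq4}
a^+\le m(e+1)+(l+1)r.
\end{equation}

A monomial of degree $s+1$ has at most $s+1$ divisors of degree $s$, so $a^+\ge ae/(s+1)$. As $r\le(s+1)a$ and $l=o(e)$, the inequality (\ref{eq4}) shows that $a$ is bounded. Hence $r$ and $l$ are bounded. Moreover $a_{s-1}=0$, since otherwise $a\ge e$. Thus $a=m+r$. Two distinct monomials of degree $s$ have at most one common multiple of degree $s+1$, so $a^+\ge ae-\binom a2$. Now (\ref{eq4}) says that $re$ is bounded. Therefore $r=0$ for large $e$.
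\end{proof}

Let $P=\bigoplus P_j=F[x_1,\ldots,x_e]$. The ideals in the conclusion of Proposition~\ref{prop5} are the ideals $U+\mm^{s+1}$, where $U\subset P_s$ is a subspace of dimension $m$. Such an ideal has $m+\nu_{s+1}(e)-\dim P_1U$ generators, and $\dim P_1U\le me$. Thus Propositions~\ref{prop4} and \ref{prop5} have the following consequence.

\begin{corollary}
Fix $s\ge2$ and $m\ge0$. For all sufficiently large $e$ and all $w$, the class of the set of subspaces $U\subset P_s$ with $\dim U=m$ and $\dim P_1U=w$ lies in $\MM$.
\end{corollary}

Next we exchange the roles of the forms and of their linear syzygies. Let $A=F^3$ and $V=F^v$. To a subspace $W\subset A\otimes V$, with annihilator $W^\perp\subset A^*\otimes V^*$, we associate the graded module
$$
E_W=(A^*\otimes\Sym V^*)\,/\,W^\perp\cdot\Sym V^*
$$
and its Hilbert series $h_W(z)=3+(\dim W)z+\ldots$ By generic freeness, the Hilbert series takes finitely many values in a family of finitely generated graded modules over a scheme of finite type over $\Z$, and each of them on a constructible set.

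\begin{proposition}\label{prop6}
For all $v$, $b$ and every series $h$, the class of the set of subspaces $W\subset A\otimes V$ with $\dim W=b$ and $h_W=h$ lies in $\MM$.
\end{proposition}

\begin{proof}
Fix $m$. For a $3\times m$ matrix $\varphi$ with entries in $P_1$, write the Hilbert series of the cokernel of $\varphi:P(-1)^m\to P^3$ as $B_\varphi(z)/(1-z)^e$. The polynomial $B_\varphi$ does not change when new variables are adjoined. The entries of $\varphi$ span a space of dimension $j\le3m$. Hence the polynomials $B_\varphi$, for all $e$ and all fields, form a finite set. Let $\Phi_e(B)$ be the set of matrices with $B_\varphi=B$. Stratification by the span of the entries gives
$$
[\Phi_e(B)]=\sum_{j\le3m}\gb{e}{j}\,[\Phi^\circ_j(B)],
$$
where $\Phi^\circ_j\subset\Phi_j$ consists of the matrices whose entries span all linear forms. So $[\Phi_e(B)]$ is polynomial in $\LLL^e$.

Choose $s\ge2$ greater than the degrees of all the $B_\varphi$, and consider
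$$
\Gamma_e=\{(\varphi,u):\ u\in(P_s)^m,\ \varphi u=0\}.
$$
If the components of $u$ span a subspace $U$, the possible $\varphi$ form a vector space of dimension $3(me-\dim P_1U)$. The set of $u$ with a given span $U$ has class $\prod_{0\le i<\dim U}(\LLL^m-\LLL^i)$. By the Corollary, $[\Gamma_e]\in\MM$ for large $e$.

On the other hand, let $B_\varphi=B=\sum\beta_iz^i$. In degree $s+1$ the cokernel of $\varphi$ has dimension $p_B(e)=\sum\beta_i\,\nu_{s+1-i}(e)$. The possible $u$ form the kernel of $(P_s)^m\to(P_{s+1})^3$. Therefore
$$
[\Gamma_e]=\LLL^{m\nu_s(e)-3\nu_{s+1}(e)}\sum_B\LLL^{p_B(e)}\,[\Phi_e(B)].
$$
The polynomial $\nu_j$ has degree $j$, and only indices $j\ge2$ occur in $p_B$. Hence $\deg(p_B-p_{B'})\ge2$ for $B\ne B'$. By Proposition~\ref{prop2}, $[\Phi_e(B)]\in\MM$ for all $B$ and all $e$.

We may assume that $h=h_W$ for some $W$ of dimension $b$. Take $e=v$, $m=3v-b$ and $B=(1-z)^vh$. A point of $\Phi_e(B)$ is then a subspace $W$ as in the statement together with a basis of $W^\perp$. It remains to divide by $[\GL_m]$.
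\end{proof}

\section{Configurations of points in the plane.}

We regard a point of $\PP^2$ as a line $\lambda\subset A$. For subspaces $\Lambda\subset A$ and $W\subset A\otimes V$, put
$$
W_\Lambda=\{x\in V:\ \Lambda\otimes x\subset W\}.
$$
We need two properties of the module $E_W$. First, its fibre at a point $x\in V$ is dual to $\{\alpha\in A:\alpha\otimes x\in W\}$. So, over an algebraically closed field, its support is the union of the spaces $W_\lambda$, $\lambda\in\PP^2$.

Second, the quotient of $E_W$ by the submodule generated by $\lambda^\perp\subset A^*$ is $\Sym W_\lambda^*$. Suppose that $V=V'\oplus V''$ and $W=W'\oplus(\lambda\otimes V'')$ with $W'\subset A\otimes V'$. Then $W^\perp=W'^\perp\oplus(\lambda^\perp\otimes V''^*)$, and as a graded vector space
$$
E_W=E_{W'}\oplus\bigoplus_{j\ge1}\Sym (W'_\lambda)^*\otimes\Sym^jV''^*.
$$
Since $W_\lambda=W'_\lambda\oplus V''$, this gives
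\begin{equation}\label{eq5}
h_W-(1-z)^{-\dim W_\lambda}=h_{W'}-(1-z)^{-\dim W'_\lambda}.
\end{equation}

Let $Z_k\subset(\PP^2)^k$ be the set of $k$-tuples of distinct points. For a constructible subset $Z\subset Z_k$, non-negative integers $v$, $b$ and $\cc=(c_1,\ldots,c_k)\in\Z_{\ge0}^k$, let $C_Z(v,b,\cc)$ be the set of tuples $(\lambda_1,\ldots,\lambda_k,W)$ such that
$$
(\lambda_1,\ldots,\lambda_k)\in Z,\quad W\subset A\otimes F^v,\quad\dim W=b,\quad\dim W_{\lambda_i}=c_i.
$$
Let $C_Z(v,b,\cc;h)$ be its subset on which $h_W=h$. For $T\subset\{1,\ldots,k\}$, let $\one_T$ be the characteristic vector of $T$.

\begin{proposition}\label{prop7}
Suppose that, at every point of $Z$, the lines $\lambda_i$ with $i\in T$ span a subspace $\Lambda$ of a fixed dimension $\rho\in\{1,2\}$ which contains no other $\lambda_i$. Then the sequence
$$
[C_Z(v+N,\ b+\rho N,\ \cc+N\one_T)],\qquad N\ge0,
$$
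is polynomial in $\LLL^N$. For $T=\{k\}$, the same is true of the subsets on which $h_W$ is equal to
$$
h_N=h+(1-z)^{-c_k-N}-(1-z)^{-c_k}.
$$
\end{proposition}

\begin{proof}
Let $V=F^{v+N}$. The subspace $V_1=W_\Lambda=\bigcap_{i\in T}W_{\lambda_i}$ has codimension $f\le\sum_{i\in T}(v-c_i)$. Fix $V_1$ and a complement $V_2$ to it. The image of $W$ under the projection $A\otimes V\to(A/\Lambda)\otimes V_1$ has dimension at most
$$
\dim W/(\Lambda\otimes V_1)=b-\rho(v-f).
$$
Let $V_1'\subset V_1$ be the smallest subspace such that this image lies in $(A/\Lambda)\otimes V_1'$. Its dimension $j$ is at most $2\dim W/(\Lambda\otimes V_1)$. So $f$ and $j$ are bounded independently of $N$.

Fix $V_1'$ and a complement $V''$ to it in $V_1$, and put $V'=V_1'\oplus V_2$. The component in $A\otimes V''$ of any element of $W$ lies in $\Lambda\otimes V''\subset W$. Hence
\begin{equation}\label{eq6}
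W=W'\oplus(\Lambda\otimes V''),\qquad W'\subset A\otimes V'.
\end{equation}
Here $\dim V''=N+v-f-j$. One has $W_{\lambda_i}=W'_{\lambda_i}\oplus V''$ for $i\in T$, and $W_{\lambda_i}=W'_{\lambda_i}$ for $i\notin T$.

Thus the tuples $(\lambda_1,\ldots,\lambda_k,W')$ which arise are those over $Z$ satisfying the following conditions. The space $V_1'$ equals $W'_\Lambda$ and is minimal in the above sense. The dimension of $W'$ is $b-\rho(v-f-j)$. The dimension of $W'_{\lambda_i}$ is $c_i-(v-f-j)$ for $i\in T$, and $c_i$ otherwise. These conditions do not involve $N$. For $T=\{k\}$, by (\ref{eq5}), neither does the condition $h_W=h_N$. If $g_{f,j}$ is the class of the set of such tuples, the class in question is
$$
\sum_{f,j}\gb{v+N}{f}\gb{v+N-f}{j}\,g_{f,j}.
$$
This holds for all $N\ge0$, because the product of the two Gaussian coefficients vanishes when $v+N<f+j$.
\end{proof}

\begin{proposition}\label{prop8}
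For all $k$, $v$, $b$, $\cc$ and $h$ one has $[C_{Z_k}(v,b,\cc;h)]\in\MM$.
\end{proposition}

\begin{proof}
We use induction on $k$. The case $k=0$ is Proposition~\ref{prop6}. We may assume that $h\in\Z[z,(1-z)^{-1}]$. Let $\cc'=(c_1,\ldots,c_{k-1})$. We claim that, for large $N$, the map
$$
C_{Z_k}(v+N,b+N,\cc+N\one_{\{k\}};h_N)\longrightarrow C_{Z_{k-1}}(v+N,b+N,\cc';h_N)
$$
which forgets $\lambda_k$ is bijective on points over every field $F$. Then the class of the left hand side lies in $\MM$ for large $N$. By Propositions~\ref{prop7} and \ref{prop2} it lies in $\MM$ for $N=0$, as required.

To prove the claim, take a point of the right hand side. For large $N$ the series $h_N$ has a pole of order $c_k+N$ at $z=1$. So the support of $E_W$ has dimension at least $N$. Hence, over the algebraic closure of $F$, there is a point $\lambda\in\PP^2$ with $c=\dim W_\lambda\ge N-2$. The subspace $\lambda\otimes W_\lambda$ has codimension at most $b+2$ in $W$. For $\lambda'\ne\lambda$ it meets $\lambda'\otimes W_{\lambda'}$ in zero, so $\dim W_{\lambda'}\le b+2$. Thus, for large $N$, the point $\lambda$ is the only candidate for $\lambda_k$. It differs from $\lambda_1,\ldots,\lambda_{k-1}$, since $c>c_i$ for $i<k$. It remains to check that $\lambda$ is defined over $F$ and that $c=c_k+N$.

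Let $\alpha_1,\alpha_2,\alpha_3:W\to V$ be the three components, and let $\lambda=(1:t_2:t_3)$ after renumbering. On $\lambda\otimes W_\lambda$ the map $\alpha_1$ is injective and $\alpha_i=t_i\alpha_1$. So $\rk\alpha_1\ge N-2$ and $\rk(\alpha_i-t_i\alpha_1)\le b+2$. In bases defined over $F$, choose an invertible submatrix $D_1$ of $\alpha_1$ of size $N-2$, and let $D_i$ be the corresponding submatrix of $\alpha_i$. The eigenspace of $D_1^{-1}D_i$ for the eigenvalue $t_i$ has dimension at least $N-b-4>(N-2)/2$. Therefore the minimal polynomial of $t_i$ over $F$ divides more than $(N-2)/2$ invariant factors of this matrix. So it has degree one, and $t_i\in F$.

The construction of the decomposition (\ref{eq6}), with $\Lambda=\lambda$, now gives a space $V'$ of dimension at most $(v+2)+2(b+2)$. By (\ref{eq5}), the pole of $h_N-(1-z)^{-c}$ at $z=1$ has order at most $v+2b+6$. For large $N$ this forces $c=c_k+N$.
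\end{proof}

Call three points of $\PP^2$, distinct or not, {\em collinear} if they lie on a line.

\begin{proposition}\label{prop9}
If a subset of $(\PP^2)^k$ is defined by requiring some triples of points to be collinear and some others not to be, then its class lies in $\MM$.
\end{proposition}

\begin{proof}
Call a constructible set $Z\subset Z_k$ {\em admissible} if $[C_Z(v,b,\cc)]\in\MM$ for all $v$, $b$ and $\cc$. Taking $v=b=0$ and $\cc=0$, one sees that then $[Z]\in\MM$. Summing over $h$ in Proposition~\ref{prop8} shows that $Z_k$ is admissible.

For $|T|\ge2$, let $Z(T)\subset Z_k$ be the set on which the points $\lambda_i$, $i\in T$, lie on a line containing no other $\lambda_i$. Let $Z$ be admissible, and consider a point of $C_Z(v+N,b+2N,\cc+N\one_T)$. Let $\Lambda\subset A$ be the span of the $\lambda_i$, $i\in T$. Then
$$
\dim W_\Lambda\ge N+v-\sum_{i\in T}(v-c_i),\qquad \dim\Lambda\cdot\dim W_\Lambda\le b+2N.
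$$
For large $N$ this implies $\dim\Lambda=2$. It also excludes $\lambda_i\subset\Lambda$ for $i\notin T$, since that would give $c_i\ge\dim W_\Lambda$. So, for large $N$,
$$
C_Z(v+N,b+2N,\cc+N\one_T)=C_{Z\cap Z(T)}(v+N,b+2N,\cc+N\one_T).
$$
By Propositions~\ref{prop7} and \ref{prop2}, the class of the right hand side lies in $\MM$ for $N=0$ as well. Thus $Z\cap Z(T)$ is admissible, and by subtraction so is $Z\setminus Z(T)$.

Treating the sets $T$ one after another, we find that all atoms of the Boolean algebra generated by the $Z(T)$ are admissible. A subset of $Z_k$ defined by collinearity conditions is a disjoint union of atoms. A subset of $(\PP^2)^k$ as in the statement splits, according to which points coincide, into such subsets of the spaces $Z_{k'}$, $k'\le k$.
\end{proof}

The last step is the classical construction of von Staudt, as used in \cite{Mn} and \cite{BB}.

\smallskip
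\begin{proof}[Proof of Theorem~\ref{theo1}]
It is enough to show that $[Y]\in\MM$ for an affine scheme $Y$ of finite type over $\Z$. Write each equation of $Y$ as an equality of two polynomials with non-negative coefficients, and introduce a variable for each step of their evaluation. This presents $Y$ in a space with coordinates $y_0,\ldots,y_m$ by the equations $y_0=0$, $y_1=1$ and equations of the forms $y_i+y_j=y_l$ and $y_iy_j=y_l$.

Let $Y'$ be the set of configurations of points $\xi$, $\eta$, $\delta$, $\pi_{ij}$ ($0\le i,j\le m$) in $\PP^2$ such that:
\begin{enumerate}
\item no three of $\xi,\eta,\pi_{00},\pi_{11}$ are collinear, and no triple $(\xi,\eta,\pi_{ii})$ is collinear;
\item the triples $(\xi,\eta,\delta)$, $(\pi_{00},\pi_{11},\delta)$, $(\pi_{00},\pi_{11},\pi_{ii})$, $(\pi_{ii},\eta,\pi_{ij})$ and $(\pi_{jj},\xi,\pi_{ij})$ are collinear;
\item the triple $(\pi_{0j},\pi_{il},\delta)$ is collinear for each equation $y_i+y_j=y_l$, and the triple $(\pi_{00},\pi_{1j},\pi_{il})$ is collinear for each equation $y_iy_j=y_l$.
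\end{enumerate}
A unique element of $\PGL_3$ takes $\xi,\eta,\pi_{00},\pi_{11}$ to $(1:0:0)$, $(0:1:0)$, $(0:0:1)$, $(1:1:1)$. After that, the conditions 1 and 2 say that $\delta=(1:1:0)$ and $\pi_{ij}=(y_i:y_j:1)$, with $y_0=0$, $y_1=1$ and arbitrary $y_2,\ldots,y_m$. The determinants of the triples in the condition 3 are $y_i+y_j-y_l$ and $y_l-y_iy_j$. Hence $[Y']=[\PGL_3]\cdot[Y]$. By Proposition~\ref{prop9}, $[Y']\in\MM$, and therefore $[Y]\in\MM$.
\end{proof}

\section{Numbers of ideals, Hodge--Deligne polynomials and Galois representations.}

Let $a_{n,d}(q)$ be the number of ideals of colength $n$ in $\FF_q[[x_1,\ldots,x_d]]$. Counting points over $\FF_q$ is a homomorphism $\KK\to\Q$ which sends $\LLL$ to $q$.

\begin{corollary}
For every scheme $Y$ of finite type over $\Z$ there are finitely many pairs $(n_i,d_i)$ and rational functions $f_i\in R$ such that, for all prime powers $q$,
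$$
\#Y(\FF_q)=\sum_if_i(q)\,a_{n_i,d_i}(q).
$$
\end{corollary}

\begin{remark}
Inverting $\LLL$ alone would not be enough. A general one-parameter subgroup of the torus acts on $H^n_{\AA^d,0}$ and fixes only the monomial ideals. So $a_{n,d}(q)$ is congruent modulo $q-1$ to a number independent of $q$. This fails for the number of points of $\mathrm{Spec}\,\FF_2$.
\end{remark}

The freedom in the choice of $\Sigma$ gives statements about individual Hilbert schemes.

\begin{theorem}\label{theo2}
Fix an integer $j\ge0$ and an irreducible constituent $\theta$ of the Galois representation $H^i(Y_{\overline\Q},\Q_\ell)$, where $Y$ is a smooth projective variety over $\Q$. Each of the following holds for every sufficiently large $n$ and for all $d$ with at most $n-1$ exceptions.
\begin{enumerate}
\item The Hodge--Deligne polynomial of the complex variety $H^n_{\AA^d,0}$ contains a monomial $u^av^b$ with $a-b=j$. In particular (for $j=1$), the class of $H^n_{\AA^d,0}$ in $K_0(\VV_\C)$ is not a polynomial in $\LLL$.
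\item Some Tate twist of $\theta$ has non-zero multiplicity in the alternating sum of the $\ell$-adic cohomology groups of $H^n_{\AA^d,0}$ over $\overline\Q$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\omega:\KK\to R$ be a non-zero $R$-linear map. The set of pairs $(n,d)$ with $\omega([H^n_{\AA^d,0}])=0$ cannot satisfy the condition imposed on $\Sigma$ in Theorem~\ref{theo1}. So, for each large $n$, it contains at most $n-1$ pairs $(n,d)$.

The ring $\Z[u,v]$ is a free $\Z[uv]$-module with basis $1,u,v,u^2,v^2,\ldots$ For the first statement, let $\omega$ be the coefficient of $u^j$ in the Hodge--Deligne polynomial with respect to this basis, with $uv$ identified with $\LLL$. It is non-zero on the $j$th power of an elliptic curve over $\Q$.

The Grothendieck group of $\ell$-adic Galois representations is a free module over $\Z[\LLL^{\pm1}]$, where $\LLL$ acts by the twist by $\Q_\ell(-1)$. A basis consists of one irreducible representation from each class of Tate twists. For the second statement, let $\omega$ be the coefficient of $\theta$ in the alternating sum of the cohomology groups with compact support. By Deligne's purity theorem, $\theta$ occurs in only one cohomology group of $Y$. Hence $\omega$ is non-zero on a model of $Y$ over $\Z$.
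\end{proof}

Finally, we return to the Hilbert schemes of the affine spaces themselves. Over $K_0(\VV_\C)[\LLL^{-1}]$ the equation (\ref{eq1}) gives $\HH_{\AA^d,0}(t)=\left(\HH_{\AA^d}(t)\right)^{\LLL^{-d}}$. Clearing denominators in Theorem~\ref{theo1}, we obtain the following.

\begin{corollary}
Suppose that a subring of $K_0(\VV_\C)[\LLL^{-1}]$ contains $\LLL^{-1}$ and all the classes $[H^n_{\AA^d}]$, and is closed under the power structure. Then, for every complex variety $Y$ defined over $\Q$, it contains the product of $[Y]$ with finitely many factors of the form $\LLL^i-1$.
\end{corollary}

\end{document}
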